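\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cov}{Cov}

\title[On the order of phase transitions]{On the order of phase transitions in Ashkin--Teller, clock and cubic models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that each ergodic Gibbs state of a ferromagnet with spins in a finite abelian group obeys the first Griffiths inequality after a global rotation of the spins. No assumption is made on the temperature.

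We combine this with negative correlations between spin components to find all translation invariant Gibbs states on $\Z^d$ of the Ashkin--Teller model with $U\le 0<J$ and $\cosh 2J>e^{-2U}$, and of the $q$-state clock model with $q$ even. These models have no latent heat, and in dimensions $d\ge3$ their spontaneous magnetization is continuous. In particular it vanishes at the transition.

We obtain the last two properties also for the classical Heisenberg model with a cubic anisotropy that favours the body diagonals.
\end{abstract}

\maketitle

\section{Introduction}
A theorem of Lebowitz~\cite{Leb} says that, outside a countable set of temperatures, the translation invariant Gibbs states of the Ising model are mixtures of the plus and minus states. Messager, Miracle-Sol\'e and Pfister~\cite{MMP} and Pfister~\cite{Pf} extended it to abelian ferromagnets satisfying Ginibre's inequality. The exceptional temperatures are those with a latent heat, so these results leave the order of the transition undecided. For the Ising model the exceptional set was shown to be empty much later, by Bodineau~\cite{Bod} below the critical temperature, by Aizenman, Duminil-Copin and Sidoravicius~\cite{ADS} at the critical point in dimension three, and by Raoufi~\cite{Rao} in general. The last two proofs, like the one for the $\varphi^4$ model~\cite{GPPS}, apply a switching lemma to two independent copies of a one-component system.

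In the Ashkin--Teller model~\cite{AT} the two copies interact through a four-body term with coupling constant $U$. Lis~\cite{Lis}, following Chayes and Shtengel~\cite{CS}, developed random currents for this model. He proved the Simon and Gaussian inequalities when $U\le0$ and $\cosh 2J\ge e^{-2U}$, where $J$ is the two-body coupling constant. This raises the question of whether the transition in this range is continuous, as it is for $U=0$. In the plane the phase diagram is known for $U>0$~\cite{ADG}. For $U<0$, Dober~\cite{Dob} proved subcritical sharpness along curves on which the two copies have different coupling constants. As far as we know, the order of the transition in dimensions $d\ge3$ was not known for any $U<0$.

The answer is expected to be delicate. In three dimensions the transition is predicted to be continuous and of XY type for small $U<0$, but of first order for arbitrarily small $U>0$~\cite{DBGK,AZ}. Similar predictions exist for two other classical systems with a discrete symmetry. The $q$-state clock model should have a continuous transition for $q\ge4$, but not for $q=3$ (see~\cite{Osh}, where the proposed additional ordered phases are also discussed). A Heisenberg ferromagnet on a cubic crystal should have a continuous transition if its easy axes are the body diagonals, and a first order one if they are the coordinate axes~\cite{Aha,Che}.

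In this article we prove the continuous side of these predictions for the Ashkin--Teller model with $U\le 0<J$ and $\cosh 2J>e^{-2U}$, for all clock models with even $q$, and for the cubic Heisenberg model with any strength of the anisotropy. None of them has a latent heat in any dimension $d\ge2$, and their spontaneous magnetization is a continuous function of the coupling constants when $d\ge3$ (Theorem~\ref{thm:cont}). For the first two models we determine the translation invariant Gibbs states at every temperature. Either there is only one, or there are exactly four, respectively $q$, ergodic ones (Theorems~\ref{thm:AT} and~\ref{thm:clock}).

The main new ingredient is a short general argument. In a representation by currents with strictly positive weights, inserting a symmetric spin monomial amounts to inserting a bounded positive function of the current. Subtracting a small multiple of this monomial from the Boltzmann weight, at a positive density of places, can therefore only lower the pressure. It follows that the first Griffiths inequality holds in \emph{every} translation invariant Gibbs state, including those that arise from frustrated boundary conditions. Applied to high powers of an order parameter, the inequality forces that order parameter to point along an easy direction (Theorem~\ref{thm:pos}).

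We then push the system with boundary conditions or a field along a \emph{hard} direction. By known negative correlation inequalities, this can only suppress the order in the perpendicular component. Yet the system responds along an easy direction, so the perpendicular component is ordered, and it must have been ordered before the push. For $U=0$ this gives a new proof of the results of~\cite{ADS,Rao} for the nearest-neighbour model on $\Z^d$.

We do not prove sharpness: an interval of temperatures with zero magnetization and infinite susceptibility is not excluded. We also do not treat odd $q\ge5$, or models with a continuous symmetry.

The sections are arranged as follows. Sect.~\ref{sec:models} contains the definitions, and Sect.~\ref{sec:pos} the positivity theorem. We apply it to the Ashkin--Teller model in Sect.~\ref{sec:AT}, and to the clock and cubic models in Sect.~\ref{sec:clock}. In Sect.~\ref{sec:cont} we deduce continuity of the magnetization.

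\section{The models and their phases}\label{sec:models}
Fix $d\ge2$. Let $\Lambda_n=\{-n,\dots,n\}^d$, let $E_n$ be the set of nearest-neighbour edges inside $\Lambda_n$, and let $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. We write $f_x$ for the translate of a function $f$ by $x\in\Z^d$. Each model has spins $S_v\in\R^N$, an a priori measure for these spins, and a Boltzmann weight $w$ on every edge $e=uv$.

In the \emph{Ashkin--Teller model}, $S_v=(\sigma_v,\tilde\sigma_v)$ is uniform on $\{-1,1\}^2$. With $\sigma_e=\sigma_u\sigma_v$ and $\tilde\sigma_e=\tilde\sigma_u\tilde\sigma_v$, the weight is
\[
w=\exp\big(J(\sigma_e+\tilde\sigma_e)+U(\sigma_e\tilde\sigma_e+1)\big).
\]
Unless stated otherwise we assume that
\begin{equation}\label{eq:range}
J>0,\qquad U\le0,\qquad \cosh 2J>e^{-2U}.
\end{equation}

In the \emph{clock model}, $S_v=(\cos\theta_v,\sin\theta_v)$ with $\theta_v$ uniform on the multiples of $2\pi/q$, and $w=\exp(JS_u\cdot S_v)$ with $J>0$. We always take $q\ge4$ even.

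In the \emph{cubic model}, $S_v=(S_v^1,S_v^2,S_v^3)$ lies on the unit sphere, and again $w=\exp(JS_u\cdot S_v)$ with $J>0$. The a priori measure is proportional to
\[
\exp\big(-\lambda[(S^1)^4+(S^2)^4+(S^3)^4]\big)\,dS,\qquad\lambda>0,
\]
where $dS$ is the uniform measure.

By a \emph{phase} we mean a translation invariant Gibbs state on $\Z^d$. A phase is \emph{pure} if it is ergodic under translations. The \emph{spontaneous magnetization} is
\[
m^*=\max_\nu|\nu(S_0)|,
\]
where $\nu$ runs over all phases. We denote by $\langle\cdot\rangle_n$ the measure on the graph $(\Lambda_n,E_n)$ with free boundary conditions. The following standard facts hold for all nearest-neighbour models with compact spins and a positive continuous weight~\cite{Geo}.
\begin{itemize}
\item[(F1)] Every phase is a mixture of pure phases in a unique way. If $\nu$ is pure and $f^1,\dots,f^k$ are bounded local functions, then the average of $\nu(f^1_{x_1}\cdots f^k_{x_k})$ over $x_1,\dots,x_k\in\Lambda_n$ tends to $\nu(f^1)\cdots\nu(f^k)$.
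\item[(F2)] Subsequential limits of the following are phases: measures on growing tori, averages of translates of Gibbs measures in growing boxes, and phases. The coupling constants may converge along the sequence.
\item[(F3)] There is $C<\infty$ such that $\nu(F)\le e^{Cn^{d-1}}\langle F\rangle_n$ for every Gibbs state $\nu$, every $n\ge1$, and every function $F\ge0$ of the spins in $\Lambda_n$.
\item[(F4)] Let $f$ be local and continuous. If the Boltzmann weight is multiplied by $\exp(\eps\sum_xf_x)$, then the pressure is convex in $\eps$. Its right derivative at $\eps=0$ is $\max_\nu\nu(f)$, and this maximum over phases is attained at a pure phase.
\end{itemize}
By (F4), the pressure is differentiable in a coupling constant exactly when the conjugate observable has the same mean in all phases. By convexity the derivative is then continuous. For the coupling constant $J$ this is the absence of latent heat. Also by (F4), $m^*$ is the largest response to an infinitesimal magnetic field.

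\section{Currents and positivity}\label{sec:pos}
We begin with a criterion that transfers a sign from free boundary conditions to all phases. For a fixed $k$, let $X_n$ be the set of $x\in(2k+1)\Z^d$ with $x+\Lambda_k\subseteq\Lambda_n$. The boxes $x+\Lambda_k$, $x\in X_n$, are disjoint.

\begin{lemma}\label{lem:crit}
Let $f$ be a bounded real function of the spins in $\Lambda_k$. Suppose that for all sufficiently small $\eps>0$ and all $n$,
\begin{equation}\label{eq:crit}
\Big\langle\prod_{x\in X_n}(1-\eps f_x)\Big\rangle_n\le1.
\end{equation}
Then $\nu(f)\ge0$ for every phase $\nu$.
\end{lemma}
\begin{proof}
Take $\eps\|f\|_\infty<1$. Translation invariance, Jensen's inequality and (F3) give
\[
|X_n|\,\nu\big(\log(1-\eps f)\big)\le\log\nu\Big(\prod_{x\in X_n}(1-\eps f_x)\Big)\le Cn^{d-1}.
\]
Since $|X_n|$ is of order $n^d$, we get $\nu(\log(1-\eps f))\le0$. Divide by $\eps$ and let $\eps\to0$.
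\end{proof}

Let now $G$ be a finite abelian group with character group $\hat G$. Consider spins $\theta_v\in G$ with the uniform a priori measure, and an edge weight $w(\theta_u-\theta_v)>0$. We call the model a \emph{ferromagnet} if
\[
w=\sum_{\gamma\in\hat G}\hat w(\gamma)\gamma\qquad\text{with}\quad\hat w(\gamma)>0\ \text{ for all }\gamma\in\hat G.
\]
A \emph{monomial} is a finite product $\chi=\prod_v\gamma_v(\theta_v)$ of characters. Its \emph{charge} is $\prod_v\gamma_v\in\hat G$, and $\chi$ is \emph{neutral} if the charge is trivial. A \emph{rotation} adds the same element of $G$ to all spins.

\begin{proposition}[First Griffiths inequality for phases]\label{prop:gri}
In a ferromagnet, $\re\nu(\chi)\ge0$ for every phase $\nu$ and every neutral monomial $\chi$.
\end{proposition}
\begin{proof}
Orient the edges in the positive coordinate directions, and write $\nabla_e\theta=\theta_u-\theta_v$ for $e=uv$. A \emph{current} is a map $\n:E_n\to\hat G$. It is \emph{sourceless} if $\prod_e\n_e(\nabla_e\theta)=1$ for all $\theta$. Otherwise this product sums to zero over $\theta$. Expanding all edge weights, we see that the partition function is proportional to the sum of $\prod_e\hat w(\n_e)$ over sourceless currents. Let $\mathbf E_n$ be the expectation under the corresponding probability measure on currents.

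Suppose that $\chi$ depends on the spins in $\Lambda_k$. As $\chi$ is neutral, it equals $\prod_v\gamma_v(\theta_v-\theta_0)$. Joining each $v$ to the origin by a path, we can write it as $\prod_{e\in E_k}a_e(\nabla_e\theta)$ with $a_e\in\hat G$. Multiplying the weight of $e$ by $a_e(\nabla_e\theta)$ replaces the coefficient $\hat w(\n_e)$ by $\hat w(\n_e\bar a_e)$. For $f=\re\chi$ we therefore define
\[
\hat f(\n)=\frac12\prod_{e\in E_k}\frac{\hat w(\n_e\bar a_e)}{\hat w(\n_e)}+\frac12\prod_{e\in E_k}\frac{\hat w(\n_ea_e)}{\hat w(\n_e)}.
\]
The translates by $x\in X_n$ involve disjoint sets of edges, and hence
\begin{equation}\label{eq:currents}
\Big\langle\prod_{x\in X_n}(1-\eps f_x)\Big\rangle_n=\mathbf E_n\Big[\prod_{x\in X_n}(1-\eps\hat f_x)\Big].
\end{equation}
The function $\hat f$ is positive and bounded independently of $n$. For $\eps\le1/\|\hat f\|_\infty$ every factor on the right lies in $[0,1]$, and Lemma~\ref{lem:crit} applies.
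\end{proof}

\begin{theorem}[Positivity of pure phases]\label{thm:pos}
Every pure phase of a ferromagnet is a rotation of a pure phase $\nu$ in which $\nu(\chi)\ge0$ for all monomials $\chi$.
\end{theorem}
\begin{proof}
Let $\nu$ be any pure phase. Take monomials $\chi^1,\dots,\chi^k$ whose product is neutral, and set $z=\nu(\chi^1)\cdots\nu(\chi^k)$. A product of $\ell$ arbitrary translates of each $\chi^i$ is again neutral. By Proposition~\ref{prop:gri} and (F1), $\re z^\ell\ge0$ for all $\ell\ge1$. This is possible only if $z$ is real and nonnegative.

Let $\Gamma\subseteq\hat G$ consist of the charges of products $\chi^1\cdots\chi^k$ in which all $\nu(\chi^i)$ are nonzero. It is a subgroup, since complex conjugation inverts the charge. Assign to the charge of such a product the number $\prod_i\nu(\chi^i)/|\nu(\chi^i)|$. By the first paragraph, this is a well defined homomorphism from $\Gamma$ to the unit circle. It extends to $\hat G$, and is thus the evaluation at some $g\in G$. After rotation by $-g$, all monomials have nonnegative mean.
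\end{proof}

The clock model is a ferromagnet, as one sees by expanding the exponential. For the Ashkin--Teller model we use the variables $\varphi=(\sigma+\tilde\sigma)/2$ and $\tilde\varphi=(\sigma-\tilde\sigma)/2$ of~\cite{Lis}. The spin $Z_v=\varphi_v+i\tilde\varphi_v$ is a fourth root of unity. With $\zeta=Z_u\bar Z_v$, one checks that
\begin{equation}\label{eq:fourier}
w=(1+\hat w_2)+\hat w_1(\zeta+\bar\zeta)+\hat w_2\zeta^2,
\end{equation}
where $2\hat w_1=e^{2U}\sinh2J$ and $2\hat w_2=e^{2U}\cosh2J-1$.

\begin{corollary}\label{cor:ATsym}
Consider the Ashkin--Teller model with $J>0$ and $\cosh2J>e^{-2U}$, where $U$ may have either sign. In every pure phase $\nu$, and for all $u,v\in\Z^d$,
\[
|\nu(\sigma_0)|=|\nu(\tilde\sigma_0)|\qquad\text{and}\qquad\nu(\sigma_u\sigma_v)=\nu(\tilde\sigma_u\tilde\sigma_v).
\]
\end{corollary}
\begin{proof}
By~\eqref{eq:fourier} the model is a ferromagnet with $G=\Z/4\Z$. Theorem~\ref{thm:pos} shows that $\nu(Z_0)$ is real or purely imaginary, and that $\nu(Z_uZ_v)$ is real. It remains to note that $2\im(Z_uZ_v)=\sigma_u\sigma_v-\tilde\sigma_u\tilde\sigma_v$.
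\end{proof}

\begin{remark}
For a set $A$ of four vertices and $\chi=\prod_{v\in A}Z_v$, Proposition~\ref{prop:gri} reads
\[
\nu(\sigma_A)+\nu(\tilde\sigma_A)\le\sum_{B\subset A,\,|B|=2}\nu(\sigma_B\tilde\sigma_{A\setminus B}),
\]
where $\sigma_A=\prod_{v\in A}\sigma_v$. For two independent Ising models in the same state this is the Lebowitz inequality. Combining two copies into one complex spin goes back at least to Dunlop~\cite{Dun77}. The point here is that the two copies may be in different phases. Taking the four vertices far apart shows at once that an ordered Ising phase cannot coexist with a disordered one.
\end{remark}

The argument adapts to the cubic model. There we write
\[
Z_v=e^{-i\pi/4}(S_v^1+iS_v^2)=\rho_ve^{i\theta_v},\qquad\rho_v\ge0,
\]
so that $(S^1)^4+(S^2)^4=\rho^4(3-\cos4\theta)/4$. Conditionally on all third components $S^3$, the angles have density proportional to
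\begin{equation}\label{eq:angles}
\exp\Big(\sum_{uv}J\rho_u\rho_v\cos(\theta_u-\theta_v)+\sum_v\tfrac\lambda4\rho_v^4\cos4\theta_v\Big).
\end{equation}

\begin{proposition}\label{prop:diag}
In every pure phase $\nu$ of the cubic model, neither $|\nu(S_0^i)|$ nor $\nu(S_u^iS_v^i)$ depends on $i\in\{1,2,3\}$.
\end{proposition}
\begin{proof}
We first show that $\re\nu(Z_{v_1}\cdots Z_{v_{4\ell}})\ge0$ for all $\ell\ge1$ and all vertices $v_1,\dots,v_{4\ell}$, say in $\Lambda_k$. Write the exponent in~\eqref{eq:angles} as $\sum_jK_j\cos\vartheta_j$, where $j$ runs over edges and vertices, and $\vartheta_j$ is $\theta_u-\theta_v$ or $4\theta_v$ accordingly. Let $\mathcal J=E_k\cup\Lambda_k$. There are integers $a_j$ with $\sum_i\theta_{v_i}=\sum_{j\in\mathcal J}a_j\vartheta_j$. For $\delta\in(0,1)$ define
\[
g=\rho_{v_1}\cdots\rho_{v_{4\ell}}\mathbf 1\{\min_{\Lambda_k}\rho\ge\delta\},\qquad
f=g\cos\Big(\sum_{j\in\mathcal J}a_j\vartheta_j\Big)\prod_{j\in\mathcal J}e^{-\delta K_j\cos\vartheta_j}.
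\]
Condition on $S^3$ in $\Lambda_n$, and expand $e^{K\cos\vartheta}=\sum_{p\in\Z}I_p(K)e^{ip\vartheta}$ in Bessel functions. This gives a conditional version of~\eqref{eq:currents}, with integer valued currents $(\n_j)$ of weight $\prod_jI_{\n_j}(K_j)$, and with
\[
\hat f(\n)=\frac g2\sum_{\pm}\prod_{j\in\mathcal J}\frac{I_{\n_j\pm a_j}((1-\delta)K_j)}{I_{\n_j}(K_j)}\ge0.
\]
The ratio of $I_p(K)$ to $(K/2)^{|p|}/|p|!$ lies between $1$ and $e^{K^2/4}$. When $g\neq0$, the $K_j$ with $j\in\mathcal J$ stay in a fixed compact subset of $(0,\infty)$. Each factor in $\hat f$ is then at most a constant times $(1+|\n_j|)^{|a_j|}(1-\delta)^{|\n_j|}$. Hence $\hat f$ is bounded, uniformly in $S^3$, and~\eqref{eq:crit} holds. Lemma~\ref{lem:crit} gives $\nu(f)\ge0$, and the claim follows as $\delta\to0$.

As in the proof of Theorem~\ref{thm:pos}, we conclude that $\nu(Z_0)^4\ge0$ and $\nu(Z_uZ_v)^2\ge0$. The first inequality means that $|\nu(S_0^1)|=|\nu(S_0^2)|$. By the second, $\im(Z_uZ_v)=S_u^2S_v^2-S_u^1S_v^1$ has mean zero. Permuting the components finishes the proof.
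\end{proof}

\section{The Ashkin--Teller model}\label{sec:AT}
We use the random-cluster representation of~\cite{PV,CM}, which we now recall. Set
\[
c_{00}=e^{2U-2J},\qquad c_{10}=c_{01}=1-c_{00},\qquad c_{11}=4\hat w_2.
\]
Under~\eqref{eq:range} these numbers are positive, and
\begin{equation}\label{eq:neg}
c_{00}c_{11}-c_{10}c_{01}=e^{4U}-1\le0.
\end{equation}
Call a pair $(i,j)\in\{0,1\}^2$ \emph{allowed} at $e$ if $i=1$ implies $\sigma_e=1$, and $j=1$ implies $\tilde\sigma_e=1$. The weight $w$ is the sum of $c_{ij}$ over the allowed pairs. Given the spins, we choose independently for each edge an allowed pair $(\omega_e,\tilde\omega_e)$ with probability proportional to $c_{\omega_e\tilde\omega_e}$. We use the same symbol for a measure on spins and for its extension to $(\omega,\tilde\omega)$. Note that
\begin{equation}\label{eq:ES}
\omega_e-\tilde\omega_e\quad\text{has conditional mean}\quad\tfrac12c_{10}(\sigma_e-\tilde\sigma_e).
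\end{equation}

For partitions $\pi,\tilde\pi$ of $\partial\Lambda_n$, define a measure on configurations on $E_n$ by
\[
\phi_n^{\pi,\tilde\pi}(\omega,\tilde\omega)\propto2^{k^\pi(\omega)+k^{\tilde\pi}(\tilde\omega)}\prod_{e\in E_n}c_{\omega_e\tilde\omega_e}.
\]
Here $k^\pi$ counts the clusters after identifying the vertices in each block of $\pi$. We write $1$ for the partition with one block and $0$ for the partition into singletons. The law of $(\omega,\tilde\omega)$ under $\langle\cdot\rangle_n$ is $\phi_n^{0,0}$. If one conditions on $\sigma=1$ on $\partial\Lambda_n$, it becomes $\phi_n^{1,0}$.

Order the configurations so that $\omega$ increases and $\tilde\omega$ \emph{decreases}. Given all other variables, the odds of $\omega_e=1$ are $c_{1\tilde\omega_e}/c_{0\tilde\omega_e}$ if the endpoints of $e$ are already connected in $\omega$ and $\pi$, and half of this otherwise. By~\eqref{eq:neg} these odds are increasing in our order, and symmetrically the odds of $\tilde\omega_e=1$ are decreasing. Holley's criterion~\cite[Theorem 4.8]{GHM} shows that every $\phi_n^{\pi,\tilde\pi}$ lies stochastically between $\phi_n^{0,1}$ and $\phi_n^{1,0}$.

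Conditioning on the edges outside a smaller box gives a measure of the same form in that box. Hence, as for the usual random-cluster model~\cite{Gri}, $\phi_n^{1,0}$ decreases and $\phi_n^{0,1}$ increases to translation invariant measures $\phi^{1,0}$ and $\phi^{0,1}$. The first dominates the second, and they are exchanged by swapping $\omega$ and $\tilde\omega$.

\begin{proposition}\label{prop:RC}
Under~\eqref{eq:range} we have $\phi^{1,0}=\phi^{0,1}$.
\end{proposition}
\begin{proof}
Let $\mu_n$ be $\langle\cdot\rangle_n$ conditioned on $\sigma=1$ on $\partial\Lambda_n$. These are the plus and free boundary conditions compared in~\cite{ADS}. By~\eqref{eq:ES} and monotonicity, for every $e\in E_n$,
\[
\tfrac12c_{10}\,\mu_n(\sigma_e-\tilde\sigma_e)=\phi_n^{1,0}(\omega_e-\tilde\omega_e)\ge\phi^{1,0}(\omega_e-\tilde\omega_e)\ge0.
\]
Average over the translates of $e$ in $E_n$ and let $n\to\infty$ along a subsequence. By (F2) the left-hand side tends to $\frac12c_{10}\,\mu(\sigma_e-\tilde\sigma_e)$ for some phase $\mu$. This is zero by Corollary~\ref{cor:ATsym} and (F1). Therefore $\phi^{1,0}(\omega_e)=\phi^{1,0}(\tilde\omega_e)$, and by the swap symmetry $\phi^{1,0}$ and $\phi^{0,1}$ have the same one-variable marginals. Since they are stochastically ordered, they are equal.
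\end{proof}

We denote the common measure by $\phi$.

\begin{theorem}\label{thm:AT}
Let $d\ge2$ and assume~\eqref{eq:range}. If $m^*=0$, then the Ashkin--Teller model has exactly one phase. If $m^*>0$, then it has exactly four pure phases, and these differ by global flips of $\sigma$ and $\tilde\sigma$. The pressure is continuously differentiable in $(J,U)$ throughout the range~\eqref{eq:range}.
\end{theorem}
\begin{proof}
Let $\nu$ be a phase. We first show that $(\omega,\tilde\omega)$ has law $\phi$ under $\nu$. Let $f$ be an increasing local function and $\eps>0$. Choose $k$ so that $f$ depends only on $E_k$ and $\phi_k^{1,0}(f)\le\phi(f)+\eps$. Under $\phi_n^{0,0}$, each $f_x$ with $x\in X_n$ has conditional mean at most $\phi(f)+\eps$ given the edges outside $x+E_k$. By the Azuma--Hoeffding inequality, the event
\[
\frac1{|X_n|}\sum_{x\in X_n}f_x\ge\phi(f)+2\eps
\]
has $\phi_n^{0,0}$-probability at most $e^{-cn^d}$ for some $c>0$ and all large $n$. By (F3) its $\nu$-probability tends to zero as well. Taking expectations gives $\nu(f)\le\phi(f)+2\eps$. The matching lower bound follows in the same way from $\phi_k^{0,1}$ and Proposition~\ref{prop:RC}. Thus $\nu(f)=\phi(f)$, and increasing local functions determine the law.

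The measure $\phi$ is translation invariant and has finite energy. By the theorem of Burton and Keane~\cite{BK}, each of $\omega$ and $\tilde\omega$ has at most one infinite cluster. The spins $\sigma$ and $\tilde\sigma$ are constant on the clusters of $\omega$ and $\tilde\omega$ respectively. By the Gibbs property, their conditional law given $(\omega,\tilde\omega)$ is invariant under flipping any one finite cluster. If $\nu$ is also invariant under both global flips, then all clusters, finite or not, carry independent uniform signs. Hence there is only one flip invariant phase $\bar\mu$.

Averaging any pure phase over the four global flips gives $\bar\mu$. By the uniqueness in (F1), any two pure phases differ by such a flip. If $m^*>0$, then the four images are distinct by Corollary~\ref{cor:ATsym}. In general, the average of $\bar\mu(\sigma_x\sigma_y)$ over $x,y\in\Lambda_n$ is at least $\phi(0\leftrightarrow\infty\text{ in }\omega)^2$. So if $m^*=0$, then by (F1) and symmetry all clusters are finite, and every phase equals $\bar\mu$.

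Finally, $\sigma_e$, $\tilde\sigma_e$ and $\sigma_e\tilde\sigma_e$ are flip invariant. They have the same means in all phases, and the last statement follows from (F4).
\end{proof}

\section{Clock and cubic models}\label{sec:clock}
In both models we split the spin into orthogonal parts, $S=(s,T)$, and single out a component $t$ of $T$ along a hard direction. For the clock model let
\[
s=\sin(\theta+\pi/q),\qquad T=t=\cos(\theta+\pi/q).
\]
Since $q$ is even, the set of spin values is invariant under $s\mapsto-s$ and under $t\mapsto-t$. For the cubic model let
\[
s=S^3,\qquad T=(S^1,S^2),\qquad t=\rho\cos\theta=(S^1+S^2)/\sqrt2.
\]
The next inequality is of a known type~\cite{Dun76,KPV}, and its proof follows~\cite{CC}.

\begin{lemma}\label{lem:neg}
On a finite graph, consider the measure whose density with respect to the a priori measure is proportional to
\[
\exp\Big(\sum_{uv}(Ks_us_v+\tilde K\,T_u\cdot T_v)+\sum_v(hs_v+\tilde ht_v)\Big),\qquad K,\tilde K,h,\tilde h\ge0.
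\]
Then $\Cov(F,\tilde F)\le0$ whenever $F$ is of the form $s_u$ or $s_us_v$, and $\tilde F$ is of the form $t_{u'}$ or $T_{u'}\cdot T_{v'}$.
\end{lemma}
\begin{proof}
Let $r=|s|$ and $\rho=|T|=\sqrt{1-r^2}$. Given $r$, the signs of $s$ and the directions of $T$ are independent. The signs form an Ising model with couplings $Kr_ur_v$ and fields $hr_v$. The directions form a model with couplings $\tilde K\rho_u\rho_v$ and fields $\tilde h\rho_v$. It is an Ising model in the clock case, and a plane rotator with the additional terms $\frac\lambda4\rho_v^4\cos4\theta_v$ in the cubic case.

Both systems satisfy the Griffiths--Ginibre inequalities~\cite{Gin}. Hence the conditional mean of $F$ is increasing in $r$, and that of $\tilde F$ is decreasing in $r$. Moreover, the logarithm of the first partition function has nonnegative mixed second derivatives in $r$, and that of the second has nonnegative mixed second derivatives in $\rho$. Reversing the order in all coordinates preserves supermodularity, so both are supermodular in $r$. The law of $r$ therefore satisfies the FKG lattice condition. By conditional independence, $\Cov(F,\tilde F)$ is the covariance of the two conditional means, which is nonpositive by the FKG inequality.
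\end{proof}

Let $H_s=\sum_vs_0s_v$ and $H_T=\sum_vT_0\cdot T_v$, where $v$ runs over the $d$ coordinate vectors. Then $H=H_s+H_T$ is the observable conjugate to $J$. For $K,\tilde K\in\R$ and $h,\tilde h\ge0$ define
\[
\Phi(K,h;\tilde K,\tilde h)=\max_\nu\nu(KH_s+hs_0+\tilde KH_T+\tilde ht_0),
\]
where $\nu$ runs over the phases of the unperturbed model. By Lemma~\ref{lem:neg}, the finite volume pressure has nonpositive mixed derivatives between the parameters of $s$ and those of $T$. By (F4), $\Phi$ is a directional derivative of the limiting pressure. Consequently, for pairs $A\ge A'$ and $B\ge B'$ in $\R\times[0,\infty)$, ordered coordinatewise,
\begin{equation}\label{eq:sub}
\Phi(A;B)+\Phi(A';B')\le\Phi(A;B')+\Phi(A';B).
\end{equation}

\begin{lemma}\label{lem:equi}
Suppose that there is $c>0$ with $\nu(H_T)=c\,\nu(H_s)$ for all phases $\nu$. Then $\nu(H)$ is the same for all phases.
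\end{lemma}
\begin{proof}
Apply~\eqref{eq:sub} with $A=(c,0)$, $B'=(-1,0)$ and $A'=B=(0,0)$. The right-hand side is zero, and the left-hand side is $c\max_\nu\nu(H_s)-c\min_\nu\nu(H_s)$.
\end{proof}

By Proposition~\ref{prop:diag}, the cubic model satisfies this assumption with $c=2$. This proves the following.

\begin{theorem}\label{thm:cubic}
For $d\ge2$ and $\lambda>0$, the pressure of the cubic model is continuously differentiable in $J>0$. In every pure phase the magnetization is a multiple of one of the vectors $(\pm1,\pm1,\pm1)$.
\end{theorem}

We turn to the clock model. For a finitely supported $a:\Z^d\to\Z$, write $a\theta=\sum_va_v\theta_v$ and $\nu[a]=\nu(\cos a\theta)$. Let $\langle\cdot\rangle_n^+$ be the measure with $\theta=0$ outside $\Lambda_n$. By Ginibre's inequality~\cite{Gin}, these measures converge to a phase $\mu^+$. It is invariant under $\theta\mapsto-\theta$, and $\mu^+(\cos(\theta_u-\theta_v))>0$ for every edge $uv$. The next lemma is a version of the propagation arguments of~\cite{Leb,MMP,Pf}.

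\begin{lemma}\label{lem:gin}
Let $\nu$ be a phase and $D(a)=\mu^+[a]-\nu[a]$. Then $D(a)\ge0$ for all $a$. If $D(a)=D(b)=0$ and $\mu^+[b]>0$, then $D(a\pm b)=0$.
\end{lemma}
\begin{proof}
Let $\theta$ have law $\langle\cdot\rangle_n^+$. Independently, let $\theta'$ have the Gibbs law in $\Lambda_n$ with a boundary condition $\eta$. Substitute $\theta=\alpha-\beta$ and $\theta'=\alpha+\beta$, where $\alpha_v,\beta_v$ run over the multiples of $\pi/q$ modulo $2\pi$, and $\alpha_v=\beta_v=\eta_v/2$ outside $\Lambda_n$. The pair $(\alpha,\beta)$ has weight
\[
\prod_{v\in\Lambda_n}(1+\cos q\alpha_v\cos q\beta_v)\prod_{uv}\exp\big(2J\cos(\alpha_u-\alpha_v)\cos(\beta_u-\beta_v)\big).
\]
This is a positive semidefinite kernel. Hence the expectation $Q(f,g)$ of $2f(\alpha)g(\beta)$ is a positive semidefinite bilinear form, and it remains so after averaging $\eta$ over $\nu$.

Take $f(\alpha)=\sin a\alpha$ and $g(\alpha)=\sin(a+2b)\alpha$. As $n\to\infty$, we have $Q(f,f)\to D(a)$ and $Q(g,g)\to D(a+2b)$. This proves that $D\ge0$. Furthermore,
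\[
2f(\alpha)g(\beta)=\cos\big((a+b)\theta-b\theta'\big)-\cos\big((a+b)\theta'-b\theta\big),
\]
and sines have mean zero under $\langle\cdot\rangle_n^+$. The Cauchy--Schwarz inequality thus gives
\[
\big(\mu^+[a+b]\,\nu[b]-\nu[a+b]\,\mu^+[b]\big)^2\le D(a)D(a+2b).
\]
Under our assumptions this says that $\mu^+[b]D(a+b)=0$. The same applies to $-b$.
\end{proof}

Together with Theorem~\ref{thm:pos}, the lemma shows that $m^*=\mu^+(\cos\theta_0)$, and that $\mu^+$ maximizes $\nu(H)$ among all phases.

\begin{theorem}\label{thm:clock}
Let $d\ge2$, let $q\ge4$ be even, and let $J>0$. The pure phases of the clock model are the rotations of $\mu^+$. They coincide if $m^*=0$, and there are $q$ of them if $m^*>0$. The pressure is continuously differentiable in $J$.
\end{theorem}
\begin{proof}
We first prove that $\nu(H)$ is the same for all phases.

Suppose that $m^*>0$. For $z\ge0$ consider the convex function
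\[
\Psi(z)=\max_\nu\nu(z\cos\theta_0-H).
\]
By Theorem~\ref{thm:pos}, the magnetization of a pure phase points along one of the $q$ spin values, and rotations do not change $H$. If $0\le h\le\tilde h\tan(\pi/q)$, then the spin value closest to the direction of the field $hs+\tilde ht$ is $\theta=0$. It follows that for such $h$ and $\tilde h$,
\[
\Phi(-1,h;-1,\tilde h)=\Psi\big(h\sin(\pi/q)+\tilde h\cos(\pi/q)\big).
\]
Let $z>0$ and $0<\delta\le z\tan^2(\pi/q)$. Apply~\eqref{eq:sub} with the two values $0$ and $\delta/\sin(\pi/q)$ for $h$, and the two values $z/\cos(\pi/q)$ and $(z+\delta)/\cos(\pi/q)$ for $\tilde h$. We get
\[
\Psi(z+2\delta)+\Psi(z)\le2\Psi(z+\delta).
\]
A convex function with this property is affine on $(0,\infty)$. As $\Psi$ is continuous at zero and $\Psi(z)/z\to m^*$ at infinity, we obtain $\Psi(1)=m^*-\min_\nu\nu(H)$. A phase $\nu$ attaining the maximum in $\Psi(1)$ must then minimize $\nu(H)$ and satisfy $\nu(\cos\theta_0)=m^*>0$. For this phase Lemma~\ref{lem:gin} gives $D\equiv0$, by adding one vertex at a time. So the minimum of $\nu(H)$ equals its maximum $\mu^+(H)$.

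Suppose next that $m^*=0$. Under $\langle\cdot\rangle_n^+$, and given $|s|$ and $t$, the signs of $s$ form a ferromagnetic Ising model with plus boundary conditions. Since $|s_v|\ge\sin(\pi/q)$, the probability that $v$ is connected to the boundary in its FK representation is at most $\langle s_v\rangle_n^+/\sin(\pi/q)$. This tends to $m^*=0$. The other clusters carry uniform signs, so $\mu^+$ is invariant under $s\mapsto-s$. It is also invariant under $\theta\mapsto-\theta$, and hence under all rotations.

In particular $\mu^+(\cos(\theta_u+\theta_v))=0$. By Theorem~\ref{thm:pos} and Lemma~\ref{lem:gin}, $\nu(e^{i(\theta_u+\theta_v)})=0$ in every phase. This means that $\nu(H_s)=\nu(H_T)$, and Lemma~\ref{lem:equi} applies.

In both cases the pressure is differentiable by (F4). Moreover, for every phase, $D$ vanishes at the functions $a$ with $a\theta=\theta_u-\theta_v$ for an edge $uv$. By Lemma~\ref{lem:gin} it vanishes whenever $\sum_va_v=0$.

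Now let $\nu$ be pure, and rotate it so that all monomials have nonnegative mean. For any $a$, let $M_n$ be the average of the translates of $e^{ia\theta}$ over $\Lambda_n$. Then $|M_n|^2$ is an average of functions $\cos b\theta$ with $\sum_vb_v=0$, so
\[
\nu[a]^2=\lim_n\nu(|M_n|^2)=\lim_n\mu^+(|M_n|^2)\ge\mu^+[a]^2.
\]
Since $0\le\nu[a]\le\mu^+[a]$, equality holds. Sines have mean zero under both measures, and therefore $\nu=\mu^+$. Its rotations are distinct if $m^*>0$, and we have seen that they coincide if $m^*=0$.
\end{proof}

\section{Continuity of the magnetization}\label{sec:cont}
From now on $d\ge3$. Let $\bar S_R$ be the average of the spins over $\Lambda_R$. For a phase $\nu$, put
\[
L(\nu)=\lim_{R\to\infty}\nu(|\bar S_R|^2).
\]
By (F1), $L(\nu)$ is the mean of the squared magnetization over the pure components of $\nu$. Hence $L(\nu)\le(m^*)^2$.

We use the infrared bound~\cite{FSS,FILS} in the following form. Suppose that $w$ is the product of $\exp(\kappa S_u\cdot S_v)$, with $\kappa>0$, and a positive semidefinite kernel. Let $\nu$ be a limit of measures on tori of even side. Then the Fourier transform of $x\mapsto\nu(S_0\cdot S_x)$ consists of an atom of mass $L(\nu)$ at zero, and a density bounded by $N/(2\kappa\sum_i(1-\cos p_i))$. The additional kernel does not affect the proof of Gaussian domination, because a product of positive semidefinite kernels is positive semidefinite. The bound is integrable for $d\ge3$, and so
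\begin{equation}\label{eq:IR}
\nu(|\bar S_R|^2)\le(m^*)^2+\eps_R/\kappa,
\end{equation}
where $\eps_R\to0$ and $\eps_R$ does not depend on the coupling constants.

In the clock and cubic models we take $\kappa=J$. In the Ashkin--Teller model we take any $\kappa>0$ such that $(J-\kappa,U)$ satisfies~\eqref{eq:range}. The remaining kernel is then positive semidefinite by~\eqref{eq:fourier}. In all cases $\kappa$ can be chosen locally constant.

\begin{theorem}\label{thm:cont}
Let $d\ge3$. The spontaneous magnetization $m^*$ is a continuous function of
\begin{itemize}
\item[(i)] $(J,U)$ in the range~\eqref{eq:range}, for the Ashkin--Teller model;
\item[(ii)] $J>0$, for the clock model with even $q\ge4$;
\item[(iii)] $(J,\lambda)\in(0,\infty)^2$, for the cubic model.
\end{itemize}
\end{theorem}
\begin{proof}
Consider a sequence of parameter values converging to a point of the given range. Let $m_n^*$ and $m^*$ be the corresponding magnetizations. We may assume that $m_n^*$ converges. A subsequential limit of phases realizing $m_n^*$ is a phase by (F2), so $\lim_nm_n^*\le m^*$.

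For the opposite inequality, let $\nu_n$ be a limit of torus measures at the $n$th parameter value, and let $\nu$ be a subsequential limit of the $\nu_n$. In~\eqref{eq:IR} for $\nu_n$, let $n\to\infty$ and then $R\to\infty$. This gives $L(\nu)\le\lim_n(m_n^*)^2$. It remains to show that $L(\nu)\ge(m^*)^2$. In cases (i) and (ii) this follows from Theorems~\ref{thm:AT} and~\ref{thm:clock}, since all pure phases have magnetization of length $m^*$.

In case (iii), a diagonal argument represents $\nu$ as a limit of measures on growing tori with converging parameters. Add a field $\tilde h>0$ acting on $t$ to these measures. By Lemma~\ref{lem:neg}, this can only decrease the mean of $s_xs_y$. Take a subsequential limit along the tori, and then a subsequential limit as $\tilde h\downarrow0$. We obtain a phase $\nu'$ of the model without field, such that
\[
\nu(s_xs_y)\ge\nu'(s_xs_y)\qquad\text{for all }x,y.
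\]
By (F4) and convexity of the pressure in $\tilde h$, the phase $\nu'$ maximizes the mean of $t_0$.

By Theorem~\ref{thm:cubic}, this maximum is $\sqrt{2/3}\,m^*$, and a pure phase attains it only if its magnetization is $(1,1,\pm1)\,m^*/\sqrt3$. Almost every pure component of $\nu'$ is therefore of this kind. Hence the average of $\nu'(s_xs_y)$ over $x,y\in\Lambda_R$ tends to $(m^*)^2/3$. Finally, $\nu$ is invariant under permutations of the three components, and we conclude that $L(\nu)\ge(m^*)^2$.
\end{proof}

Each of the three models has $m^*=0$ for small couplings and $m^*>0$ for large $J$, the latter by the infrared bound. Call a parameter value in the range of Theorem~\ref{thm:cont} a \emph{transition point} if it lies on the boundary of the set $\{m^*>0\}$.

\begin{corollary}
Let $d\ge3$. In all three models $m^*=0$ at every transition point. In the Ashkin--Teller and clock models there is a unique phase $\nu$ at such a point. In the Ashkin--Teller model it satisfies
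\[
\sum_{v\in\partial\Lambda_n}\nu(\sigma_0\sigma_v)\ge1\qquad\text{for all }n\ge1,
\]
so that the susceptibility is infinite.
\end{corollary}
\begin{proof}
The first two statements follow from Theorems~\ref{thm:cont},~\ref{thm:AT} and~\ref{thm:clock}. In the Ashkin--Teller model, the function $\mathcal G(x)=\nu(\sigma_0\sigma_x)=\phi(0\leftrightarrow x\text{ in }\omega)$ is the same for all phases. By (F2) it is continuous in $(J,U)$, and it is the limit of the two-point functions on tori. The Simon inequality of~\cite{Lis} holds on every finite graph in the range~\eqref{eq:range}, and gives
\[
\mathcal G(x)\le\sum_{v\in\partial\Lambda_n}\mathcal G(v)\,\mathcal G(x-v),\qquad x\notin\Lambda_n.
\]
Suppose that $\sum_{v\in\partial\Lambda_n}\mathcal G(v)<1$ at a transition point. Then the same holds at all nearby points. Iterating the inequality shows that $\mathcal G$ decays exponentially there, and hence $m^*=0$ in a neighbourhood of the transition point. This is a contradiction.
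\end{proof}

\begin{remark}
Some restriction on the parameters is necessary. The clock model with $q=3$ and the Ashkin--Teller model with $U=J$ are the three- and four-state Potts models, whose transitions are of first order in high dimensions~\cite{BC}. Theorem~\ref{thm:pos} applies to both. What they lack is the negative correlation in~\eqref{eq:neg} and Lemma~\ref{lem:neg}.
\end{remark}

\end{document}
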